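\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[hmargin=2.2cm,vmargin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\nosubsection}[1]{\par\medskip{\noindent\bfseries #1}\par\nopagebreak\smallskip}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{main}{Theorem}

\newcommand{\A}{\mathbb A}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
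\newcommand{\ab}{|\cdot|}

\title{Bessel--Shalika periods and endoscopy for $\SO_{2n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize by periods the generic cuspidal representations of $\SO_{2n+1}$ that are endoscopic lifts from $\SO_{2r+1}\times\SO_{2n-2r+1}$, for all $n$ and $r$ and over every number field. The problem of finding such a characterization was raised by Ginzburg and Jiang. The period is the integral over $\Sp_{2r}$ of a Fourier coefficient, and it involves no auxiliary automorphic form.

We show further that the period is a finite sum of linearly independent Euler products. There is one for each splitting $\tau\boxplus\tau'$ of the parameter with $\tau$ of degree $2r$, and its unramified part is $L(1,\tau\times\tau')$. The proof rests on the continuity of the generalized Shalika period of $\SO_{4r}$ on the smooth vectors of the whole $L^2$-spectrum.
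\end{abstract}

\maketitle

\section{\textbf{Introduction}}

\nosubsection{Motivation and context}
Let $F$ be a number field with adele ring $\A$, and let $\pi$ be a globally generic cuspidal representation of the split group $\SO_{2n+1}(\A)$. By \cite{CKPSS,GRS}, the transfer of $\pi$ to $\GL_{2n}(\A)$ is an isobaric sum
\[
\Pi=\Pi_1\boxplus\cdots\boxplus\Pi_t
\]
of distinct cuspidal representations of symplectic type, say of degrees $2n_1,\dots,2n_t$. By automorphic descent, $\pi$ is a weak lift of a generic cuspidal representation of the endoscopic group $\SO_{2r+1}\times\SO_{2n-2r+1}$ exactly when some sub-sum of $\Pi$ has degree $2r$.

The image of a functorial lift is expected to be cut out by the nonvanishing of a period. Ginzburg and Jiang \cite{GJ} proposed that the endoscopic structure of $\pi$ can be read off from periods in this way. They stated two conjectures to this effect and proved a special case. In this paper we give such a characterization for every $n$ and every elliptic endoscopic group.

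\nosubsection{Bessel--Shalika periods}
Fix a nontrivial character $\psi$ of $F\backslash\A$. Let $(L,\omega)$ be a symplectic space of dimension $2r$. Let $V_r=L\oplus L^*$ be the split quadratic space of dimension $4r$, and put $G_r=\SO(V_r)$. The stabilizer of $L$ is $\GL(L)\ltimes U$, with $U=\wedge^2L$. The group $H_r=\Sp(L)\ltimes U$ has a character $\psi_H$ that is trivial on $\Sp(L)$ and sends $x\wedge y$ to $\psi(\omega(x,y))$. The \emph{generalized Shalika period} of Jiang and Qin \cite{JQ} is
\[
\cS_r(f)=\int_{[\Sp(L)]}\int_{[U]}f(uh)\,\psi_H^{-1}(u)\,du\,dh .
\]

Now let $1\le r\le n/2$ and $\ell=n-2r$. Write the split quadratic space of dimension $2n+1$ as
\[
V=\langle x_1,\dots,x_\ell\rangle\oplus V_r\oplus Fe_0\oplus\langle x_1^*,\dots,x_\ell^*\rangle,
\]
where the $(x_i,x_i^*)$ are hyperbolic pairs, and put $G=\SO(V)$. Let $N_\ell$ be the unipotent radical of the stabilizer of the flag spanned by $x_1,\dots,x_\ell$. Put $\psi_\ell(u)=\psi\bigl(\sum_{i=1}^\ell(ux_{i+1},x_i^*)\bigr)$, where $x_{\ell+1}=e_0$. For a cusp form $\varphi$ on $G(\A)$, define
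\begin{equation}\label{period}
\cB\varphi(g)=\int_{[N_\ell]}\varphi(ug)\,\psi_\ell^{-1}(u)\,du\quad(g\in G_r(\A)),
\qquad
\cQ_r(\varphi)=\cS_r(\cB\varphi).
\end{equation}
We call $\cQ_r$ the \emph{Bessel--Shalika period}. It converges absolutely because $\varphi$ is bounded.

We claim no credit for the choice of this period, which to our understanding goes back to \cite{GJ,JQ}. All statements below refer to the definition \eqref{period}. We have not matched it against the precise wording of the conjectures in \cite{GJ}.

\nosubsection{Known results and the main difficulty}
The description of endoscopy by $L$-functions is well understood. A cuspidal $\tau$ occurs in $\Pi$ if and only if $L^S(s,\pi\times\tau)$ has a pole at $s=1$, and Jiang \cite{Ji} recovered the number $t$ from the second fundamental $L$-function. On the side of periods, the case $n=2$ is closely related to the work of Kudla, Rallis and Soudry \cite{KRS}. For a cuspidal $\tau$ of symplectic type, Jiang and Qin \cite{JQ} showed that $\cS_r$ is nonzero on the residue of the Siegel Eisenstein series attached to $\tau$. We know of no result that covers all $n$ and $r$.

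There are two obstacles. First, the dual group $\Sp_{2r}\times\Sp_{2n-2r}$ contains a maximal torus of $\Sp_{2n}$, so endoscopy puts no condition on an individual Satake parameter. Second, the definition of $\cQ_r$ does not mention $\tau$, and the period is in general not a single Euler product. The summand $\tau$ has to be produced from the nonvanishing alone.

\nosubsection{Main results}
Throughout, $\pi$ is an irreducible cuspidal representation of $G(\A)$ whose $A$-parameter $\Pi$ is generic. This includes every globally generic $\pi$. We use Arthur's classification for split special orthogonal groups \cite{Ar}. Our results therefore share its dependence on the twisted weighted fundamental lemma (see \cite{AGIKMS}).

\begin{main}\label{A}
Let $1\le r\le n/2$. The following are equivalent.
\begin{enumerate}
\item The period $\cQ_r$ is nonzero on $\pi$.
\item The representation $\pi$ is globally generic, and $\Pi$ has a sub-sum of degree $2r$.
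\item The representation $\pi$ is globally generic, and it is a weak lift of a generic cuspidal representation of $\SO_{2r+1}(\A)\times\SO_{2n-2r+1}(\A)$.
\end{enumerate}
\end{main}

In particular, a globally generic $\pi$ has cuspidal transfer if and only if all the periods $\cQ_r$ vanish on it. The next theorem computes the period.

\begin{main}\label{B}
Let $\pi$ be globally generic. Then $\cQ_r=\sum_\tau\cQ_\tau$ on $\pi$, where $\tau$ runs over the sub-sums of $\Pi$ of degree $2r$ and the linear forms $\cQ_\tau$ are linearly independent. Write $\Pi=\tau\boxplus\tau'$. If the Whittaker function of $\varphi\in\pi$ is $\prod_vW_v$, then for every sufficiently large finite set $S$ of places
\[
\cQ_\tau(\varphi)=C_\tau\,L^S(1,\tau\times\tau')\prod_{v\in S}\cQ_{\tau,v}(W_v).
\]
The linear form $\cQ_{\tau,v}$ depends only on the components at $v$ of $\psi$, of $\pi$ and of the summands of $\tau$. The constant $C_\tau\ne0$ depends only on $n$, the degrees of these summands and the Haar measures.
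\end{main}

This is the shape predicted by Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV} for the period dual to the symmetric variety $(\Sp_{2r}\times\Sp_{2n-2r})\backslash\Sp_{2n}$. The sub-sums $\tau$ correspond to the fixed points of the parameter on that variety, and $\tau\otimes\tau'$ is the tangent space at such a point. Theorem~\ref{B} also shows that the periods determine the whole partition $(n_1,\dots,n_t)$; see Corollary~\ref{partition}.

The main input is a result on $G_r$ alone. Let $\tau$ be a sum of distinct cuspidal representations of symplectic type, of total degree $2r$. It gives an $A$-parameter $\tau\boxtimes S_2$ of $G_r$, and an irreducible residual representation $\cE_\tau$ with this parameter (Section~\ref{sec:res}).

\begin{main}\label{C}
The integral $\cS_r$ converges and defines a continuous linear form on the smooth vectors of $L^2([G_r])$. It is nonzero on $\cE_\tau$. It vanishes on the orthogonal complement of $\cE_\tau$ in the part of the discrete spectrum with parameter $\tau\boxtimes S_2$.
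\end{main}

\nosubsection{Strategy of the proofs}
\textbf{Step 1: Continuity on $L^2$.}
A quantitative form of root exchange shows that $\cS_r$ is continuous on smooth $L^2$-vectors. We may therefore evaluate it term by term on the spectral expansion of $\cB\varphi$.

\textbf{Step 2: The two spectra meet in finitely many points.}
At an unramified place, only finitely many spherical representations have both a generalized Shalika functional and a Bessel functional with $\pi_v$. This removes the continuous spectrum, and it leaves only discrete parameters of the form $\tau\boxtimes S_2$. This step produces $\tau$.

\textbf{Step 3: Residual representations of a larger group.}
Suppose that a cusp form with parameter $\tau\boxtimes S_2$ had a nonzero period. Inducing it together with a summand of $\tau$ would give a discrete representation whose parameter has a repeated summand, which is impossible. This is a variant of the residue method of Jacquet and Rallis \cite{JR}. As in \cite{LO}, we use pseudo-Eisenstein series in place of truncation. Only $\cE_\tau$ survives, and its pairing with $\cB\varphi$ is the leading coefficient of Ginzburg's Rankin--Selberg integral \cite{Gi}.

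\nosubsection{Organization of the paper}
Section~\ref{sec:prelim} sets up notation and describes the orbits of $H_r$ on isotropic subspaces. Section~\ref{sec:local} contains the unramified analysis. Section~\ref{sec:L2} studies $\cS_r$ on the $L^2$-spectrum. Section~\ref{sec:res} treats $\cE_\tau$ and proves Theorem~\ref{C}. Theorems~\ref{A} and~\ref{B} are proved in Section~\ref{sec:proof}.

\section{\textbf{Preliminaries}}\label{sec:prelim}

\subsection{Notation}
We write $[J]=J(F)\backslash J(\A)$, and $\delta_J=|\det\operatorname{Ad}|$ for the modulus character of $J$. Parabolic induction and Jacquet modules are normalized, and we use the usual symbols $\times$ and $\rtimes$. Right translation is denoted by $R$. Linear forms on a unitary representation are understood on its smooth vectors.

In a quadratic space, $x\wedge y$ denotes the endomorphism $v\mapsto(y,v)x-(x,v)y$. In $L$, the product $x\cdot y\in\Sym^2L=\mathfrak{sp}(L)$ denotes $v\mapsto\omega(x,v)y+\omega(y,v)x$. For a subspace $D\subset L$, we write $D^\omega\subset L$ for its $\omega$-orthogonal and $D^\circ\subset L^*$ for its annihilator. The form $\omega$ identifies $D^\omega$ with $D^\circ$. For an isotropic subspace $Y$ of a quadratic space, $P_Y$ is its stabilizer, $N_Y$ is the unipotent radical of $P_Y$, and $V_Y=Y^\perp/Y$.

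For a character $\chi$ of $F_v^\times$, define $e(\chi)\in\mathbb R$ by $|\chi|=\ab^{e(\chi)}$. We regard the Satake parameter $c(\sigma)$ of a spherical representation $\sigma$, taken in the standard representation of the dual group, as a multiset of unramified characters. For such a multiset $\nu$, put $\nu\otimes S_2=\nu\ab^{1/2}\cup\nu\ab^{-1/2}$.

\subsection{Global $A$-parameters}\label{arthur}
A unitary cuspidal representation $\rho$ of $\GL_d(\A)$ is of \emph{symplectic type} if $L^S(s,\rho,\wedge^2)$ has a pole at $s=1$. In that case $d$ is even, $\rho$ is self-dual with trivial central character, and $\rho$ has a nonzero Shalika period \cite{JS2}.

Let $S_d$ be the $d$-dimensional irreducible representation of $\mathrm{SL}_2(\mathbb C)$. By \cite[Theorem~1.5.2]{Ar}, the discrete spectrum of a split special orthogonal group is an orthogonal sum $\bigoplus_\Psi L^2_\Psi$ of near equivalence classes. Here $\Psi=\boxplus_j\,\rho_j\boxtimes S_{d_j}$, the $\rho_j$ are self-dual and cuspidal, and the pairs $(\rho_j,d_j)$ are \emph{distinct}. For an even orthogonal group, $d_j$ is even exactly when $\rho_j$ is of symplectic type. By \cite{JS1}, any formal sum of terms $\rho\boxtimes S_d$ with $\rho$ unitary cuspidal is determined by almost all of its Satake parameters.

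The parameter is \emph{generic} if all $d_j=1$. The exponents of a unitary generic representation of $\GL_d(F_v)$ lie in $(-\frac12,\frac12)$. Since $\Pi$ is generic, the same is true of the Langlands exponents of every $\pi_v$.

\subsection{Pseudo-Eisenstein series}
Let $P=MN$ be the stabilizer in $G_r$ of an isotropic flag, with $M=\GL_{d_1}\times\cdots\times\GL_{d_k}\times G_0$. Let $\varrho=\rho_1\boxtimes\cdots\boxtimes\rho_k\boxtimes\sigma$ be an irreducible cuspidal representation of $M(\A)$, trivial on the connected split center $A_M\simeq\mathbb R_{>0}^k$. For $\lambda\in\mathbb C^k$ put
\[
I(\lambda)=\rho_1\ab^{\lambda_1}\times\cdots\times\rho_k\ab^{\lambda_k}\rtimes\sigma .
\]
Let $\cF(P,\varrho)$ be the space of smooth functions $f$ on $N(\A)M(F)\backslash G_r(\A)$ that are of type $\varrho$ under $M(\A)^1$ and compactly supported in the $A_M$-variable. Such an $f$ has a Mellin transform $\hat f(\lambda)\in I(\lambda)$. The series
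\[
\theta_f(g)=\sum_{\gamma\in P(F)\backslash G_r(F)}f(\gamma g)
\]
and the series of absolute values are rapidly decreasing \cite[II.1.10]{MW}. We have $L^2([G_r])=\bigoplus_\chi L^2_\chi$, where $\chi$ runs over the association classes of pairs $(P,\varrho)$ and $L^2_\chi$ is the closed span of the corresponding $\theta_f$ \cite[II.2.4]{MW}.

\subsection{Orbits of $H_r$ on isotropic subspaces}
Here the base field is $F$ or a completion of $F$, and $H=H_r$. Let $Y\subset V_r$ be isotropic of dimension $d\ge1$, and put $H_Y=H\cap P_Y$. Define
\[
A=L\cap Y,\qquad D=L\cap Y^\perp,\qquad C=D^\omega .
\]
Then $A\subset D$ and $\dim A+\dim C=d$.

\begin{lem}\label{orbits}
If $A\not\subset C$, then $\psi_H$ is nontrivial on $H\cap N_Y$. If $A\subset C$, then the $H$-orbit of $Y$ is determined by $d$, $\dim A$ and $\dim(C\cap D)$, and one of the following holds.
\begin{enumerate}
\item[(I)] $A=C$, so that $d=2a$. The image of $H_Y$ in $\GL(Y)\times\SO(V_Y)$ is the product of the Shalika subgroup of $\GL_{2a}$ and $H_{r-a}$. The character $\psi_H$ is the product of their standard characters, and $\delta_{H_Y}=\delta_{P_Y}^{1/2}|\det_Y|^{1/2}$ on $H_Y$.
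\item[(II)] $A=0$ and $C\subset D$, so that $C$ is an isotropic subspace of $V_Y$. The image of $H_Y$ is $(\GL_d\times H_{r-d})\ltimes N_C$, where $\GL_d$ acts diagonally on $Y$ and $C$. The character $\psi_H$ comes from $H_{r-d}$, and $\delta_{H_Y}=\delta_{P_Y}^{1/2}\delta_{P_C}^{1/2}|\det|$ on $\GL_d$.
\item[(III)] $A=0$ and $C\cap D=0$. Then $\Sp(C)$ is normal in $H_Y$. It acts on $Y$ by its standard representation and trivially on $V_Y$.
\item[(IV)] $H_Y$ has a normal unipotent subgroup on which $\psi_H$ is trivial, which acts trivially on $V_Y$, and whose image in $\GL(Y)$ is the unipotent radical of a proper parabolic subgroup.
\end{enumerate}
\end{lem}

\begin{proof}
The group $A\wedge D$ lies in $H\cap N_Y$, and $\psi_H$ is trivial on it only if $A\subset C$. Assume this from now on.

The space $Y/A$ is the graph of a map $D^\circ\to L/A$. Since $Y$ is isotropic, this map comes from an alternating map $L^*\to L$. After conjugating by $U$ we may therefore assume that $Y=A\oplus D^\circ\simeq A\oplus C$. Witt's theorem for $(L,\omega)$ now gives the classification of orbits. We have
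\[
V_Y=(D/A)\oplus(D/A)^*,\qquad H_Y=\Sp(L)_{A,D}\ltimes(A\wedge L+\wedge^2D),
\]
where the first factor of $H_Y$ is the stabilizer of $A$ and $D$. For $x\in A$, the element $x\wedge y$ acts trivially on $V_Y$ and acts on $Y$ through the map $C\to A$, $c\mapsto\omega(c,y)x$. The group $\wedge^2D$ acts trivially on $Y$ and acts on $V_Y$ through $\wedge^2(D/A)$.

Suppose that $A=C$. The trace of $c\mapsto\omega(c,y)x$ is $\omega(x,y)$, which gives the description in (I). On $\GL(A)$ we have
\[
\delta_{H_Y}=|\det|^{(2r-a+1)+(2r-a-1)},\qquad\delta_{P_Y}^{1/2}=|\det|^{4r-2a-1}.
\]

Suppose that $A=0$ and $C\subset D$. The group $N_C\subset\SO(V_Y)$ is generated by $C\wedge D$ and $\Hom(D/C,C)$. Both are images of subgroups of $H_Y$ that act trivially on $Y$. On $\GL(C)$ we have
\[
\delta_{H_Y}=|\det|^{4r-2d},\qquad\delta_{P_Y}\delta_{P_C}=|\det|^{(4r-d-1)+(4r-3d-1)}.
\]
This proves (II). Case (III) is clear.

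Two cases remain, and both are of type (IV). If $0\ne A\ne C$, take the subgroup with Lie algebra $A\cdot A^\omega\oplus A\wedge A^\omega$. Its image in $\GL(Y)$ is $\Hom(C/A,A\oplus A)$. If $A=0$ and $C_0=C\cap D$ is neither $0$ nor $C$, take the subgroup with Lie algebra $C_0\cdot C$. Its image is $\Hom(C/C_0,C_0)$.
\end{proof}

A \emph{Shalika flag} is a flag of the form $Y_j=A_j\oplus(A_j^\omega)^\circ$, where $A_1\subset\cdots\subset A_k$ are $\omega$-isotropic subspaces of $L$. Its first member is of type (I), and the spaces $Y_j/Y_1$ form a Shalika flag in $V_{Y_1}\simeq V_{r-a}$. An isotropic flag whose members have even dimension is $G_r(F)$-conjugate to a Shalika flag, unless its last member is a Lagrangian in the wrong one of the two families.

\section{\textbf{Unramified representations with both functionals}}\label{sec:local}

In this section $v$ is a finite place, and all groups are taken over $F_v$. For more on local generalized Shalika models, see \cite{JNQ}.

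\begin{lem}\label{shalika}
Let $\sigma$ be an irreducible spherical representation of $G_r$ with $\Hom_H(\sigma,\psi_H)\ne0$. Then $c(\sigma)=\nu\otimes S_2$ for a multiset $\nu=\{\mu_1^{\pm1},\dots,\mu_r^{\pm1}\}$.
\end{lem}

\begin{proof}
The representation $\sigma$ is a quotient of an unramified principal series. It suffices to prove the assertion for any such series $I$ with $\Hom_H(I,\psi_H)\ne0$. We use induction on $r$.

Write $I=\chi\rtimes I'$. The group $H$ has two orbits on isotropic lines. By Lemma~\ref{orbits}, the orbit of lines in $L$ supports no functional, and the other orbit is of type (II). By Frobenius reciprocity, the Jacquet module of $I'$ along $P_C$ carries a nonzero functional that transforms by $\chi^{-1}\ab$ under $\GL_1$ and by $\psi_H$ under $H_{r-1}$.

By the geometric lemma \cite{BZ}, this Jacquet module is filtered by representations $\chi'\boxtimes I''$ with $I''$ a principal series of $G_{r-1}$. One of them carries such a functional. Then $\chi\chi'=\ab$, so $\chi=\mu\ab^{1/2}$ and $\chi'=\mu^{-1}\ab^{1/2}$ for some $\mu$. Apply the induction hypothesis to $I''$.
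\end{proof}

Write $\mu(2)$ for the character $\mu\circ\det$ of $\GL_2$.

\begin{lem}\label{bessel}
Let $\pi_v$ be spherical, and let $\sigma$ be an irreducible representation of $G_r$ with $\Hom_{N_\ell\rtimes G_r}(\pi_v\otimes\sigma,\psi_\ell)\ne0$. If $\sigma$ is a quotient of $\mu(2)\rtimes\sigma'$ with $\mu$ unramified, then $\mu\in c(\pi_v)$.
\end{lem}

\begin{proof}
Let $V^+=V\oplus Fe$ with $(e,e)=-(e_0,e_0)$. Choose a supercuspidal representation $\zeta$ of $\GL_{\ell+1}$ that is not an unramified character. By \cite[Theorem~15.1]{GGP}, the Hom space in the statement is isomorphic to $\Hom_G((\zeta\rtimes\sigma)\otimes\pi_v,\mathbb C)$, where $\zeta\rtimes\sigma$ is a representation of $\SO(V^+)$. We have $\zeta\times\mu(2)\simeq\mu(2)\times\zeta$. Hence there is a nonzero $G$-map $\mu(2)\rtimes\sigma''\to\pi_v^\vee$, with $\sigma''=\zeta\rtimes\sigma'$.

The group $G$ has two orbits on isotropic planes $Y\subset V^+$. The closed orbit consists of the planes in $V$. It contributes the quotient $(\mu\ab^{1/2})(2)\rtimes\sigma''|_{\SO_{2n-3}}$.

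On the open orbit, $Y\cap V$ is a line $Fy$. The stabilizer of $Y$ in $G$ lies in $P_{Fy}$, and it contains the $\GL_1$-factor and the unipotent radical of $P_{Fy}$. Both act trivially on $Y^\perp/Y$, and the radical acts on $Y$ with determinant one. The moduli of $P_Y\subset\SO(V^+)$ and $P_{Fy}\subset G$ both restrict to $\ab^{2n-1}$ on $\GL_1$. So the open orbit contributes a subrepresentation $\mu\rtimes\sigma'''$ with $\sigma'''$ smooth.

One of the two pieces maps onto $\pi_v^\vee$. In either case $\mu$ lies in the supercuspidal support of $\pi_v^\vee$, and $c(\pi_v^\vee)=c(\pi_v)$.
\end{proof}

\begin{prop}\label{finite}
Let $\pi_v$ be spherical, with all exponents in $(-\frac12,\frac12)$. Let $\sigma$ be an irreducible spherical representation of $G_r$ with
\[
\Hom_H(\sigma,\psi_H)\ne0\qquad\text{and}\qquad\Hom_{N_\ell\rtimes G_r}(\pi_v,\psi_\ell\otimes\sigma)\ne0 .
\]
Then $c(\sigma)=\nu\otimes S_2$, and every member of $\nu$ lies in $c(\pi_v)$. In particular there are only finitely many such $\sigma$.
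\end{prop}

\begin{proof}
Let $\nu$ be as in Lemma~\ref{shalika}. We shall apply Lemma~\ref{bessel} to $\sigma^\vee$. For a suitable complete isotropic flag, $\sigma^\vee$ is a quotient of $\chi_1\times\cdots\times\chi_{2r}\rtimes1$ with $e(\chi_1)\ge\cdots\ge e(\chi_{2r})\ge0$. Characters with equal exponents may be listed in any order, and unitary characters may be inverted.

We use two operations. First, adjacent factors attached to unlinked segments may be interchanged \cite{Ze}. Second, an adjacent pair $\mu\ab^{1/2}\times\mu\ab^{-1/2}$ may be replaced by its quotient $\mu(2)$. Indeed, the kernel is induced from a twisted Steinberg representation and has no spherical vector.

Let $\mu\in\nu$ have maximal exponent, and suppose that $e(\mu)\ge\frac12$. Put $x=\mu\ab^{1/2}$ and $x'=\mu\ab^{-1/2}$. We may assume that the list begins with all the copies of $x$ and that it contains $x'$. Among the characters that precede $x'$, only $x$ is linked to it. Move $x'$ next to the last copy of $x$ and replace this pair by $\mu(2)$. Then move $\mu(2)$ to the front, past the other copies of $x$. Lemma~\ref{bessel} gives $\mu\in c(\pi_v)$, which contradicts $e(\mu)\ge\frac12$.

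Thus $|e(\mu)|<\frac12$ for all $\mu\in\nu$. The $\chi_j$ are then the characters $\mu\ab^{1/2}$. Their exponents lie in $(0,1)$, so they may be permuted freely. Given $\mu\in\nu$, put $\mu\ab^{1/2}$ and $\mu^{-1}\ab^{1/2}$ last. Replace the Lagrangian in the flag by the other Lagrangian containing the preceding member. This keeps the Borel subgroup and inverts the last character, so the last pair can be replaced by $\mu(2)$. No remaining character equals $\mu\ab^{\pm3/2}$, so $\mu(2)$ can be moved to the front. Lemma~\ref{bessel} gives $\mu\in c(\pi_v)$.
\end{proof}

\section{\textbf{The generalized Shalika period on the $L^2$-spectrum}}\label{sec:L2}

\subsection{Continuity}

\begin{prop}\label{cont}
The iterated integral $\cS_r(f)$ converges for every smooth vector $f$ of $L^2([G_r])$. On vectors of a fixed level it is bounded by an $L^2$-Sobolev norm.
\end{prop}

\begin{proof}
Choose a symplectic basis $e_{\pm1},\dots,e_{\pm r}$ of $L$, and let $L_i$ be the span of the $e_{\pm j}$ with $j>i$. Let $t$ act on $e_{\pm i}$ by $t_i^{\pm1}$. We let $t$ run over the split component of a Siegel set of $\Sp(L)$, so that $|t_1|\gg\cdots\gg|t_r|\gg1$. Every point of the Siegel set has the form $tc$ with $c$ in a fixed compact set. The modulus of the Borel subgroup of $\Sp(L)$ is $\prod|t_i|^{2(r-i)+2}$, and $\prod|t_i|^{-1}$ is integrable over the cone. It therefore suffices to prove
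\begin{equation}\label{bound}
\Bigl|\int_{[U]}f(ut)\psi_H^{-1}(u)\,du\Bigr|\le\|f\|\prod_{i=1}^r|t_i|^{2(r-i)+1}.
\end{equation}
Here and below $\|\cdot\|$ denotes some Sobolev norm, which depends only on the level.

We exchange roots as in \cite[Lemma~7.1]{GRS}. Put
\[
\cY_i=e_{-i}\wedge L_i,\qquad\cX_i=\Hom(Fe_{-i},L_i)\subset\GL(L),\qquad U_i=\wedge^2L_i\oplus\bigoplus_{j\le i}e_j\wedge L_{j-1}.
\]
Then $U_0=U$ and $U_{i-1}=U_i\oplus\cY_i$. Let $J_i=\cX_1\cdots\cX_iU_i$. This is a unipotent group, and $\psi_H|_{U_i}$ extends to a character of $J_i$ that is trivial on the $\cX_j$. Let $\Lambda_{i,t}(f)$ be the corresponding Fourier coefficient of $f$, evaluated at $t$. Since $t$ normalizes $J_i$ and fixes its character, $\Lambda_{i,t}$ is equivariant under $J_i(\A)$.

Let $Q$ be the parabolic subgroup of $G_r$ defined by the positive weights of $t$. Its Levi subgroup is $\GL_2^r$. The group $J_r$ lies in the unipotent radical of a Borel subgroup of $Q$, and $t$ lies in a Siegel set for this Borel subgroup. On a Siegel set, a smooth $L^2$-function is bounded by a Sobolev norm times the square root of the modulus character \cite{Be}. Hence
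\begin{equation}\label{start}
|\Lambda_{r,t}(f)|\le\|f\|\,\delta_Q^{1/2}(t)=\|f\|\prod_i|t_i|^{4(r-i)+1}.
\end{equation}

Both $\cX_i$ and $\cY_i$ normalize $J_{i-1}\cap J_i$ and its character. Their commutators lie in $\wedge^2L_i$, and the resulting pairing is $\psi\circ\omega$ on $L_i\times L_i$, which is perfect. Fourier expansion along $\cX_i$ gives
\begin{equation}\label{exchange}
\Lambda_{i-1,t}(f)=|t_i|^{-2(r-i)}\int_{\cY_i(\A)}\Lambda_{i,t}(R(y)f)\,dy,
\end{equation}
provided that the integral converges absolutely. The power of $|t_i|$ is the modulus of $t$ on $\cY_i$.

Suppose that $|\Lambda_{i,t}(f)|\le w(t)\|f\|$ at every level. For $x\in\cX_i(\A)$ we have
\[
\Lambda_{i,t}(R(y)R(x)f)=\psi_H([y,x])\,\Lambda_{i,t}(R(y)f).
\]
Hence the finite part of $y$ in \eqref{exchange} is confined to a compact set that depends only on the level of $f$. Moreover, differentiating $f$ along $\cX_i$ multiplies the integrand by linear forms in $y_\infty$. A fixed Sobolev norm of $R(y)f$ grows at most like a fixed power of $|y_\infty|$. After enough differentiations we see that the integral converges absolutely and is at most $w(t)\|f\|$, with a new norm.

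Starting from \eqref{start} and applying this for $i=r,\dots,1$, we obtain \eqref{bound}.
\end{proof}

It follows that for $a\in C_c^\infty(G_r(\A))$ there is a unique $F_a\in L^2([G_r])$ with
\[
\cS_r(R(a)f)=\langle f,F_a\rangle\qquad(f\in L^2([G_r])).
\]
It is a smooth vector. Taking approximate identities, we see that $\cS_r$ vanishes on a closed invariant subspace if and only if all the $F_a$ are orthogonal to it.

\subsection{Periods of pseudo-Eisenstein series}
Call $(P,\varrho)$ \emph{regular symplectic} if $\rho_1,\dots,\rho_k$ are distinct and of symplectic type. Then $G_0\simeq G_{r_0}$ for some $r_0\ge0$. Put $\lambda_0=(\frac12,\dots,\frac12)$, and let $\cS_0$ be the identity map of $\mathbb C$.

\begin{prop}\label{pseudo}
Let $(P,\varrho)$ be regular symplectic, and let $f\in\cF(P,\varrho)$.
\begin{enumerate}
\item If the flag of $P$ is not conjugate to a Shalika flag, then $\cS_r(\theta_f)=0$.
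\item If it is a Shalika flag, then $\cS_r(\theta_f)$ depends only on $\hat f(\lambda_0)$. It is nonzero for some $f$ if and only if $\cS_{r_0}$ is nonzero on $\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $k$. There is nothing to prove for $k=0$. Let $Y_1$ be the first member of the flag, and let $f_1$ be the sum of $f$ over $P(F)\backslash P_{Y_1}(F)$. Since $\theta_{|f|}$ is bounded and $[H]$ has finite volume, we may unfold:
\[
\cS_r(\theta_f)=\sum_Y\int_{H_Y(F)\backslash H(\A)}f_1(\gamma_Yh)\,\psi_H^{-1}(h)\,dh.
\]
Here $Y=\gamma_Y^{-1}Y_1$ runs over the $H(F)$-orbits in $G_r(F)Y_1$.

We go through Lemma~\ref{orbits}. Orbits with $A\not\subset C$ contribute zero. Orbits of type (IV) contribute zero because $\rho_1$ is cuspidal. An orbit of type (III) contributes zero because cusp forms on a general linear group have no symplectic period \cite{JR}.

For type (II), the inner integral takes the constant term along $P_C$ of a pseudo-Eisenstein series on $\SO(V_Y)$ with datum $(\rho_2,\dots,\rho_k,\sigma)$. It then pairs this constant term, over $\GL_{d_1}(F)\backslash\GL_{d_1}(\A)^1$, with forms in $\rho_1$. The result is zero, since $\rho_1$ is not among $\rho_2,\dots,\rho_k$ and $\sigma$ is cuspidal.

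Only the orbit of type (I) remains, if it lies in $G_r(F)Y_1$. In that case we may assume that $Y_1=Y=A\oplus D^\circ$, with $D=A^\omega$. Then
\begin{equation}\label{typeI}
\cS_r(\theta_f)=\int_{H_Y(\A)\backslash H(\A)}\Phi(h)\psi_H^{-1}(h)\,dh,\qquad
\Phi(g)=\int_{[H_Y]}f_1(hg)\psi_H^{-1}(h)\,d_lh,
\end{equation}
where $d_lh$ is a left Haar measure. By Lemma~\ref{orbits}(I), $\Phi$ is obtained from $f_1$ by three operations: the Mellin transform at $\lambda_1=\frac12$, the Shalika period on $\rho_1$, and the period $\cS_{r-a}$ on $\SO(V_Y)$. The induction hypothesis now gives (1), the first assertion of (2), and the ``only if'' part of the second.

Suppose that $\cS_{r_0}$ is nonzero on $\sigma$. By induction and by \cite{JS2}, we can choose $f$ with $\Phi(1)\ne0$. Let $S$ be a finite set of places, containing the archimedean ones, outside which all data are unramified. Write $L=A\oplus L'\oplus A^-$, where $A^-$ is isotropic and dual to $A$ and $L'$ is orthogonal to both. Then $\cY=A^-\wedge(L'\oplus A^-)$ is a complement to $U\cap H_Y$ in $U$.

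The group $\cX=\Hom(L/A,A)\subset\GL(L)$ lies in $N_Y$. For $x\in\cX$ and $y\in\cY$ we have $x^{-1}yx=y+z$ with $z\in A\wedge L$. If $v\notin S$, $x\in\cX(\mathcal O_v)$, $y\in\cY(F_v)$ and $g_v=1$, it follows that $\Phi(yg)=\psi_H(z)\Phi(yg)$. Taking $x$ in $\Hom(A^-,A)$ and in $\Hom(L',A)$, we see that $\Phi(yg)=0$ unless $y\in\cY(\mathcal O_v)$. Together with the Iwasawa decomposition of $\Sp(L)$, this shows that the places outside $S$ contribute the factor $1$ to \eqref{typeI}.

We are left with an integral over $H_Y(F_S)\backslash H(F_S)$. This space is locally closed in $P_Y(F_S)\backslash G_r(F_S)$. Multiplying $f$ by a smooth function on the latter space preserves $\cF(P,\varrho)$ and multiplies $\Phi$ by the same function. A nonnegative function with small support around the base point makes the integral nonzero.
\end{proof}

\begin{cor}\label{proj}
Let $\chi$ be the class of a regular symplectic datum, and let $F_{a,\chi}$ be the projection of $F_a$ to $L^2_\chi$. Then $F_{a,\chi}$ is a smooth square-integrable automorphic form. Its cuspidal components lie in the spaces $I(-\lambda_0)$ attached to the members of $\chi$. It is nonzero for some $a$ if and only if $\chi$ has a member given by a Shalika flag and a representation $\sigma$ on which $\cS_{r_0}$ is nonzero.
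\end{cor}

\begin{proof}
For every member of $\chi$, the number $\langle\theta_f,F_a\rangle=\cS_r(\theta_{R(a)f})$ depends only on $\hat f(\lambda_0)$. This proves the assertion on cuspidal components. It also shows that $F_{a,\chi}$ is finite under the center of the enveloping algebra. The last assertion follows from Proposition~\ref{pseudo}.
\end{proof}

\section{\textbf{Residual representations}}\label{sec:res}

\subsection{The representation $\cE_\tau$}
Let $\tau=\rho_1\boxplus\cdots\boxplus\rho_k$ be a sum of distinct cuspidal representations of symplectic type, of total degree $2r$. Let $P$ be the stabilizer of a Shalika flag with Levi subgroup $\prod\GL_{d_i}$, where $d_i$ is the degree of $\rho_i$. Let $\chi_\tau$ be the class of $(P,\boxtimes\rho_i)$.

By \cite[Theorem~2.1]{GRS}, $\prod_i(\lambda_i-\frac12)$ times the Eisenstein series attached to $I(\lambda)$ is holomorphic at $\lambda_0$. Its values $\cE(f')$, for $f'\in I(\lambda_0)$, are square-integrable and not all zero. We denote the representation they span by $\cE_\tau$. Only the Weyl elements that change the signs of all the $\lambda_i$ contribute to the residue. So the cuspidal components of $\cE_\tau$ lie in the spaces $I(-\lambda_0)$.

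\begin{lem}\label{irred}
The representation $\cE_\tau$ is irreducible, and it contains every $F_{a,\chi_\tau}$.
\end{lem}

\begin{proof}
Let $\mathcal D$ be the space of automorphic forms in $L^2_{\chi_\tau}$ whose cuspidal components lie in the spaces $I(-\lambda_0)$. It contains $\cE_\tau$ and the $F_{a,\chi_\tau}$. A form in $\mathcal D$ has one component for each ordering of the $\rho_i$.

Consider two orderings that differ by a transposition of adjacent terms $\rho_i,\rho_j$. Their components are the two cuspidal components of an automorphic form on the factor $\GL_{d_i+d_j}$ of a Levi subgroup, with exponent zero modulo the center. By the Maass--Selberg relation in rank one, each is the image of the other under the standard intertwining operator at zero. So one vanishes if and only if the other does.

Hence a form in $\mathcal D$ is determined by a single component, and $\mathcal D$ embeds in $I(-\lambda_0)$. At each place, $I(\lambda_0)_v=\tau_v\ab^{1/2}\rtimes1$ is a standard module, because $\tau_v$ is irreducible, unitary and generic. Its dual $I(-\lambda_0)_v$ therefore has an irreducible socle. Since $\mathcal D$ is semisimple, it is irreducible.
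\end{proof}

\subsection{Cusp forms do not contribute}

\begin{prop}\label{cusp}
Let $\sigma$ be an irreducible cuspidal representation of $G_{r_0}(\A)$ whose parameter $\Psi$ has a summand $\rho\boxtimes S_2$. Then $\cS_{r_0}$ vanishes on $\sigma$.
\end{prop}

\begin{proof}
The representation $\rho$ is of symplectic type, say of degree $2m$. Suppose that $\cS_{r_0}$ is nonzero on $\sigma$, and apply Corollary~\ref{proj} to the datum $\rho\boxtimes\sigma$ of $G_{r_0+m}$. We obtain a nonzero square-integrable automorphic form whose Satake parameters are those of $\Psi\boxplus(\rho\boxtimes S_2)$. This sum has a repeated term, contrary to \S\ref{arthur}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Continuity is Proposition~\ref{cont}. By Corollary~\ref{proj} and Lemma~\ref{irred}, $\cS_r$ is nonzero on $\cE_\tau$ and vanishes on its orthogonal complement in $L^2_{\chi_\tau}$.

The space $L^2_{\tau\boxtimes S_2}$ is the sum of its intersections with the spaces $L^2_\chi$. Suppose that $\cS_r$ is nonzero on one of these intersections, where $\chi$ is the class of $\rho_1'\boxtimes\cdots\boxtimes\rho_j'\boxtimes\sigma$ and $j\ge0$. Compare Satake parameters and use \cite{JS1}. We find that the $\rho_i'$ are distinct summands of $\tau$, and that $\sigma$ has parameter $\tau_0\boxtimes S_2$, where $\tau_0$ is the sum of the remaining summands.

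Thus $\chi$ is regular symplectic. By Corollary~\ref{proj} we may assume that it is given by a Shalika flag and that $\cS_{r_0}$ is nonzero on $\sigma$. Proposition~\ref{cusp} forces $r_0=0$. Hence $\chi=\chi_\tau$.
\end{proof}

\subsection{The Bessel pairing with $\cE_\tau$}
Let $\pr_\tau$ be the orthogonal projection of $L^2([G_r])$ onto the closure of $\cE_\tau$.

\begin{prop}\label{RS}
The map $\pr_\tau\circ\,\cB$ is nonzero on $\pi$ if and only if $\pi$ is globally generic and $\tau$ is a sub-sum of $\Pi$.
\end{prop}

\begin{proof}
Realize $\tau$ as a space of Eisenstein series on $\GL_{2r}(\A)$. On the line $\lambda=(s,\dots,s)$, our Eisenstein series is the Siegel Eisenstein series $E(f_s)$ attached to $\tau\ab^s\rtimes1$. The space $\cE_\tau$ consists of the values of $(s-\frac12)^kE(f_s)$ at $s=\frac12$, and it is stable under complex conjugation. Since $\cB\varphi$ decreases rapidly, we must decide when
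\[
Z(s)=\int_{[G_r]}\cB\varphi(g)\,E(g,f_s)\,dg
\]
has a pole of order $k$ at $s=\frac12$.

This is the Rankin--Selberg integral of \cite{GPR} if $\ell=0$, and of \cite{Gi} if $\ell>0$. Its unfolding uses only the cuspidality of $\varphi$. The choice between the two classes of Siegel parabolic subgroups is immaterial, since they are interchanged by an element of $G(F)$ that normalizes $G_r$ and $(N_\ell,\psi_\ell)$. The integral vanishes unless $\pi$ is globally generic. In that case, for decomposable data,
\begin{equation}\label{euler}
Z(s)=\frac{L^S(s+\frac12,\Pi\times\tau)}{L^S(2s+1,\tau,\wedge^2)}\prod_{v\in S}Z_v(s),\qquad
Z_v(s)=\int_{N'\backslash G_r}\int W_v(yg)\,f_{s,v}(g)\,dy\,dg .
\end{equation}
Here $N'$ is a maximal unipotent subgroup of $G_r$, and $f_{s,v}$ is evaluated through the Whittaker functional of $\tau_v$. The group $\GL_{2r}$ sits in the upper left corner of $\GL_n\subset G$, and $y$ runs over the lower left $\ell\times2r$ block of $\GL_n$. For any given $s$, the local data can be chosen so that $Z_v(s)\ne0$ \cite{So1,So2}.

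We check that $Z_v$ is holomorphic at $s=\frac12$. Choose $\vartheta<\frac12$ greater than the absolute values of the exponents of $\pi_v$ and $\tau_v$. Let $t=\operatorname{diag}(t_1,\dots,t_{2r})$. By the standard estimates (see \cite[\S15.2]{Wa} and \cite{BP}), the Whittaker functions of $\pi_v$ and of $\tau_v$ are each bounded at $t$ by a continuous seminorm times
\[
\delta^{1/2}(t)\prod_i\max(|t_i|,|t_i|^{-1})^{\vartheta},
\]
where $\delta$ is the modulus of the relevant Borel subgroup. In addition, $W_v(t)$ decreases rapidly as any of $|t_i/t_{i+1}|$ or $|t_{2r}|$ grows.

The integration over $y$ is handled one row at a time by the argument used for \eqref{exchange}. It multiplies the bound by $|\det t|^{-\ell}$. On this torus, the product of $|\det t|^{-\ell}$ and $\delta^{1/2}$ for $G$ equals the product of $|\det t|^{1/2}$ and $\delta^{1/2}$ for $G_r$. By the Iwasawa decomposition, the integral over $g$ converges for $\operatorname{Re}s+\frac12>2\vartheta$. This half-plane contains $s=\frac12$.

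The denominator in \eqref{euler} is finite and nonzero at $s=\frac12$. By \cite{JS1,Sh}, the order of the pole of the numerator there is the number of $i$ for which $\rho_i$ occurs in $\Pi$. This number is $k$ exactly when $\tau$ is a sub-sum of $\Pi$.
\end{proof}

\section{\textbf{The endoscopic expansion of the period}}\label{sec:proof}

For $\tau$ as in Section~\ref{sec:res}, define
\[
\cQ_\tau(\varphi)=\cS_r(\pr_\tau\cB\varphi)\qquad(\varphi\in\pi).
\]
By Proposition~\ref{RS}, only finitely many of these forms are nonzero.

\subsection{The spectral expansion}

\begin{thm}\label{expansion}
We have $\cQ_r=\sum_\tau\cQ_\tau$ on $\pi$.
\end{thm}

\begin{proof}
The function $\cB\varphi$ is a smooth vector of $L^2([G_r])$. By Proposition~\ref{cont}, it is enough to show that
\begin{equation}\label{goal}
\langle\cB\varphi,F_a\rangle=\sum_\tau\langle\pr_\tau\cB\varphi,F_a\rangle
\end{equation}
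for every $a$. Choose a finite place $v$ at which $\varphi$, $a$ and $\psi$ are unramified.

We first treat the continuous spectrum. Decompose it as a direct integral of isotypic representations of $G_r(F_v)$. Letting the $v$-component of $\varphi$ vary gives a $G_r(F_v)$-map into this space from the $(N_\ell,\psi_\ell)$-coinvariants of $\pi_v$. Letting the $v$-component of $\bar a$ vary gives a $G_r(F_v)$-map into it from the representation compactly induced from $(H(F_v),\psi_H)$.

Both sources are smooth and of countable dimension. Hence both maps disintegrate into maps to the fibers, defined almost everywhere \cite{Be}. A fiber of type $\sigma$ can contribute to $\langle\cB\varphi,F_a\rangle$ only if $\sigma$ is spherical and receives a nonzero map from each source. Such a unitary $\sigma$ satisfies the hypotheses of Proposition~\ref{finite}, so it belongs to a finite set. In each continuous family of Langlands' spectral decomposition, the Satake parameter at $v$ lies in a given finite set only on a set of measure zero. So the continuous spectrum contributes nothing.

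Now suppose that $L^2_\Psi$ contributes. Then some irreducible $\sigma\subset L^2_\Psi$ is orthogonal neither to $\cB\varphi$ nor to $F_a$. By Proposition~\ref{finite}, at almost every place $w$ we have $c(\sigma_w)=\nu_w\otimes S_2$, where all exponents of $\nu_w$ lie in $(-\frac12,\frac12)$. A summand $\rho\boxtimes S_d$ of $\Psi$ with $d\ge3$ would give an exponent at least $1$. Hence $\Psi=\Psi_1\boxplus(\tau\boxtimes S_2)$ with $\Psi_1$ generic.

Let $\mu\in\nu_w$. The characters $\mu\ab^{1/2}$ and $\mu\ab^{-1/2}$ have equal multiplicities in $\nu_w\otimes S_2$, and also in $c(\tau_w)\otimes S_2$. So they have equal multiplicities in $c(\Psi_{1,w})$. They cannot both occur there, because their exponents differ by $1$. Hence neither occurs, and $\Psi_1=0$.

Thus $\Psi=\tau\boxtimes S_2$, where $\tau$ is a sum of distinct cuspidal representations of symplectic type. By Theorem~\ref{C}, the projection of $F_a$ to $L^2_\Psi$ lies in $\cE_\tau$. This proves \eqref{goal}.
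\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Conditions (2) and (3) are equivalent by transfer and descent \cite{CKPSS,GRS}, together with \cite{JS1}. Theorem~\ref{expansion} and Proposition~\ref{RS} show that (1) implies (2).

Assume (2), and let $\tau$ be a sub-sum of degree $2r$. By Proposition~\ref{RS} and Lemma~\ref{irred}, the image of $\pr_\tau\circ\,\cB$ is dense in the smooth vectors of $\cE_\tau$. So $\cQ_\tau\ne0$ by Theorem~\ref{C}.

Choose $S$ so large that each such $\cQ_\tau$ is nonzero on the space $\pi^S$ of vectors that are spherical outside $S$. Let $\mathcal H^S$ be the spherical Hecke algebra of $G_r$ outside $S$. For $T\in\mathcal H^S$ and $\varphi\in\pi^S$,
\begin{equation}\label{hecke}
\cQ_\tau(\pi(T)\varphi)=\hat T(\tau\boxtimes S_2)\,\cQ_\tau(\varphi).
\end{equation}
Distinct $\tau$ give distinct characters of $\mathcal H^S$. Hence the $\cQ_\tau$ are linearly independent, and their sum $\cQ_r$ is nonzero.
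\end{proof}

\begin{cor}\label{partition}
Let $\pi$ be globally generic and let $S$ be sufficiently large. For $1\le r\le n/2$, let $m_r$ be the dimension of the span of the forms $\cQ_r\circ\pi(T)$ on $\pi^S$, for $T\in\mathcal H^S$. Put $m_0=1$ and $m_{n-r}=m_r$. Then
\[
\sum_{r=0}^nm_rx^r=\prod_{i=1}^t(1+x^{n_i}).
\]
In particular, the periods determine the partition $(n_1,\dots,n_t)$.
\end{cor}

\begin{proof}
By Theorem~\ref{expansion} and \eqref{hecke}, $m_r$ is the number of sub-sums of $\Pi$ of degree $2r$. This gives the identity. The smallest $n_i$ is the lowest positive degree in the polynomial. Divide by $1+x^{n_i}$ and repeat.
\end{proof}

\subsection{The Euler products}

\begin{proof}[Proof of Theorem~\ref{B}]
Only the product formula remains to be proved. All $L$-functions below are partial $L$-functions outside $S$, and $L^*$ denotes a leading coefficient. Put $\cL=\prod_{i<j}L(1,\rho_i\times\rho_j)$. Realize the $\rho_i$ in their Whittaker models. Let $f'=\otimes f_v'\in I(\lambda_0)$, and let $f\in\cF(P,\boxtimes\rho_i)$ satisfy $\hat f(\lambda_0)=\otimes f_v$. All local vectors are taken to be the normalized spherical ones outside $S$. We claim that
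\begin{align}
\int_{[G_r]}\cB\varphi\cdot\cE(f')&=C_1\,\frac{L^*(1,\Pi\times\tau)}{\cL\cdot L(2,\tau,\wedge^2)}\prod_{v\in S}Z_v(W_v,f_v'),\label{e1}\\
\int_{[G_r]}\theta_f\cdot\cE(f')&=C_2\,\frac{L^*(1,\tau,\wedge^2)}{L(2,\tau,\wedge^2)}\prod_iL^*(1,\rho_i\times\rho_i)\prod_{v\in S}B_v(f_v,f_v'),\label{e2}\\
\cS_r(\theta_f)&=C_3\prod_iL^*(1,\rho_i,\wedge^2)\prod_{v\in S}\Lambda_v(f_v).\label{e3}
\end{align}
Here $Z_v$, $B_v$ and $\Lambda_v$ depend only on the data at $v$. The nonzero constants depend only on the degrees and the measures.

Formula \eqref{e1} is the leading term of \eqref{euler}. The factor $\cL^{-1}$ comes from the Whittaker coefficient of the Eisenstein series on $\GL_{2r}$ \cite{Sh}.

The left side of \eqref{e2} unfolds to the pairing of $\hat f(\lambda_0)$ with the residue of $M(w_0,\lambda)f'$. Here $M(w_0,\lambda)$ is the intertwining operator for the Weyl element that changes the sign of each $\lambda_i$. The Petersson pairing on $\rho_i$ contributes $L^*(1,\rho_i\times\rho_i)$ times local pairings \cite{JS1}. The Gindikin--Karpelevich factors for the roots $2\lambda_i$ and $\lambda_i+\lambda_j$ give the quotient of exterior square values. For the roots $z=\lambda_i-\lambda_j$, the functional equation writes the factor as $L(1-z,\rho_i\times\rho_j)/L(1+z,\rho_i\times\rho_j)$ times local $\gamma$-factors at $S$. The quotient equals $1$ at $z=0$, and the $\gamma$-factors are absorbed in $B_v$.

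Formula \eqref{e3} follows by iterating \eqref{typeI}. We saw there that the places outside $S$ contribute $1$. By \cite{JS2}, the Shalika period on $\rho_i$ is $L^*(1,\rho_i,\wedge^2)$ times a product of local Shalika functionals.

By \eqref{e2}, the rule $\hat f(\lambda_0)\mapsto\pr_\tau\theta_f$ is a well-defined nonzero intertwining map from $I(\lambda_0)$ to $\cE_\tau$. It is onto the smooth vectors, by irreducibility and the Casselman--Wallach theorem. So every $\pr_\tau\cB\varphi$ has the form $\pr_\tau\theta_f$. Compare \eqref{e1} with \eqref{e2}, and fix the data at all places but one. We find that for each $W_v$ there is a vector $f_v$ with
\[
B_v(f_v,\cdot)=Z_v(W_v,\cdot).
\]
By Lemma~\ref{irred} we have $\cS_r(\theta_f)=\cS_r(\pr_\tau\theta_f)$, so $\Lambda_v$ vanishes on the left kernel of $B_v$. Hence $\cQ_{\tau,v}(W_v)\coloneqq\Lambda_v(f_v)$ is well defined, and it depends only on the data at $v$.

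For these $f_v$, the vector $\pr_\tau\cB\varphi$ equals $\pr_\tau\theta_f$ times the quotient of the global factors in \eqref{e1} and \eqref{e2}. Now \eqref{e3} gives
\[
\cQ_\tau(\varphi)=\frac{C_1C_3}{C_2}\cdot
\frac{L^*(1,\Pi\times\tau)\prod_iL^*(1,\rho_i,\wedge^2)}{\cL\cdot L^*(1,\tau,\wedge^2)\prod_iL^*(1,\rho_i\times\rho_i)}\prod_{v\in S}\cQ_{\tau,v}(W_v).
\]
Finally,
\[
L^*(1,\tau,\wedge^2)=\cL\prod_iL^*(1,\rho_i,\wedge^2),\qquad
L^*(1,\Pi\times\tau)=L(1,\tau\times\tau')\,\cL^2\prod_iL^*(1,\rho_i\times\rho_i).
\]
So the quotient of $L$-values equals $L(1,\tau\times\tau')$.
\end{proof}

\end{document}
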